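\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{question*}{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The sharp constant in the displaced disks problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed connected symplectic manifold with a compatible metric. We show that the supremum of the capacities of the balls displaced by Hamiltonian homeomorphisms of $C^0$ norm at most $\eps$ is $\mathrm{diam}(M)\,\eps+O(\eps^2)$. This determines the optimal constant in the displaced disks problem of B\'eguin, Crovisier and Le Roux, on surfaces and in all higher dimensions.
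\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and let $\G$ be the $C^0$ closure of $\Ham(M)$ in the homeomorphism group of $M$. Fix a Riemannian metric, with distance $d$, and put $\|\phi\|=\max_x d(x,\phi(x))$. A \emph{ball of capacity $a$} is the image $B$ of a symplectic embedding of $\{z\in\C^n:\pi|z|^2\leq a\}$. It is \emph{displaced} by $\phi$ if $\phi(B)\cap B=\emptyset$. We study the function
\[
A(\eps)=\sup\{a:\text{some }\phi\in\G\text{ with }\|\phi\|\leq\eps\text{ displaces a ball of capacity }a\}.
\]

The displaced disks problem of B\'eguin, Crovisier and Le Roux asks whether $A(\eps)\to0$ as $\eps\to0$. Seyfaddini \cite{Se2} solved it for surfaces. His proof, based on \cite{Se1}, gives $A(\eps)\leq C\eps^{2^{-2g-1}}$ in genus $g$. It was later solved for symplectically aspherical manifolds by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}, for $\C P^n$ by Shelukhin \cite{Sh}, and for negatively monotone manifolds by Kawamoto \cite{Ka}. These works go through the $C^0$ continuity of the spectral norm. They give at best $A(\eps)\leq C\eps$, without identifying the optimal constant.

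\begin{question*}
Does $A(\eps)/\eps$ have a limit as $\eps\to0$, and what is it?
\end{question*}

Give $T^*M$ the norm for which $v\mapsto\omega(v,\cdot)$ is an isometry. This norm is dual to a second Riemannian metric on $M$. We write $d_\omega$ for its distance and $D$ for its diameter. If the original metric is compatible with $\omega$, then $d_\omega=d$ and $D$ is the diameter of $M$.

\begin{theo}\label{main}
For every closed connected symplectic manifold and every Riemannian metric on it, there is a constant $C$ such that, for all $\eps>0$,
\[
D\eps-C\eps^2\leq A(\eps)\leq D\eps+C\eps^2 .
\]
\end{theo}

Any $\phi\neq\Id$ in $\G$ displaces a ball. Its conjugates by $\Ham(M)$ displace balls of the same capacity, and they are dense in its conjugacy class in $\G$. We thus obtain the following.

\begin{corol}
The infimum of $\|\phi\|$ over the $\phi\in\G$ which displace a ball of capacity $a>0$ is positive, and it equals $a/D+O(a^2)$ as $a\to0$. In particular, $\G$ has no dense conjugacy class.
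\end{corol}

We add three comments on the statement.

\noindent\textbf{1.} On a surface, $A(\eps)$ is also the supremum of the areas of displaced \emph{topological} disks. Indeed, a displaced closed disk lies in a displaced smooth one, and an open disk is exhausted by smooth ones. On the unit sphere we get $A(\eps)=\pi\eps+O(\eps^2)$, whereas a rotation by the angle $\eps$ displaces no disk of area greater than $2\eps$.

\noindent\textbf{2.} Nothing is assumed about $\omega|_{\pi_2(M)}$, or about the size of an isotopy from $\Id$ to $\phi$. We therefore have to prove that a $C^0$--small Hamiltonian diffeomorphism has no flux along the short homotopy to the identity (Proposition \ref{exact}). For results of this kind under additional hypotheses, see \cite{LMP,Bu,ACLS}.

\noindent\textbf{3.} We do not determine the second order term of $A$, nor do we claim that it is nonzero.

\section{Proof of Theorem \ref{main}}

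We use the convention $\omega(X_H,\cdot)=-dH$. The letter $C$ denotes constants which depend only on $M$, $\omega$, the metric and fixed auxiliary choices. Identify a neighborhood of the diagonal $\Delta\subset(M\times M,-\omega\oplus\omega)$ with a closed disk bundle $W\subset(T^*M,d(p\,dq))$, so that $\Delta$ is the zero section. Along $\Delta$, the vertical component of the vector $(0,v)$ is necessarily $\omega(v,\cdot)$. Hence the point $(q,p)$ corresponding to $(x,y)$ satisfies
\begin{equation}\label{chart}
d(q,x)\leq C\,d(x,y),\qquad |p|\leq d(x,y)+C\,d(x,y)^2 .
\end{equation}
If $\phi\in\Ham(M)$ is $C^0$--small, its graph $\Gamma_\phi$ lies in $W$, and $x\mapsto(x,\phi(x))$ pulls $p\,dq$ back to a closed $1$-form $\theta_\phi$ on $M$.

Let $L\subset T^*M$ be a closed connected exact Lagrangian, and take coefficients in $\kk=\Z/2$. By \cite{FSS,Ab,Kr}, $L$ is isomorphic to the zero section in the graded Fukaya category. Thus there are homogeneous classes in $HF(\Delta,L)$ and $HF(L,\Delta)$ whose product is the unit of $HF(\Delta,\Delta)$. Let $c_-$ and $c_+$ be the smallest and largest spectral invariants of nonzero classes in $HF(\Delta,L)$, and set $\gamma(L)=c_+-c_-$. By Poincar\'e duality, the spectral invariants of the two classes above add up to at most $\gamma(L)$. Note that $\gamma(\Gamma_\phi)$ is computed in $T^*M$; we never use the spectral norm of $\Ham(M)$.

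In the next three statements, $\phi\in\Ham(M)$ and $\|\phi\|$ is smaller than a fixed constant.

\begin{prop}\label{exact}
The form $\theta_\phi$ is exact. That is, $\Gamma_\phi$ is exact in $T^*M$.
\end{prop}

\begin{prop}\label{spectral}
We have $\gamma(\Gamma_\phi)\leq D\|\phi\|+C\|\phi\|^2$.
\end{prop}

\begin{prop}\label{capacity}
There is $\hbar>0$, independent of $\phi$, such that if $\Gamma_\phi$ is transverse to $\Delta$ and $\phi$ displaces a ball of capacity $a$, then $\min(a,\hbar)\leq\gamma(\Gamma_\phi)$.
\end{prop}

The lower bound comes from an explicit construction.

\begin{prop}\label{lower}
For small $\eps$ and any $0<a<D\eps/(1+C\eps)$, there is $\phi\in\Ham(M)$ with $\|\phi\|\leq\eps$ which displaces a ball of capacity $a$.
\end{prop}

Theorem \ref{main} follows. Since $A$ is bounded for reasons of volume, only small $\eps$ matter. A ball displaced by $\phi\in\G$ is displaced by all nearby maps, so we may assume that $\phi\in\Ham(M)$ and that $\Gamma_\phi$ is transverse to $\Delta$. Propositions \ref{exact}--\ref{capacity} give the upper bound as soon as $D\eps+C\eps^2<\hbar$, and Proposition \ref{lower} gives the lower bound.

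We now prove the propositions. Sections \ref{sec:spectral} and \ref{sec:capacity} assume Proposition \ref{exact}, whose proof in Section \ref{sec:exact} is independent of them.

\subsection{Making $\phi\times\phi^{-1}$ the identity near a point}
The following is the exchange trick of \cite{BHS}, carried out at an arbitrary scale. Put $P=(M\times M,\omega\oplus\omega)$, and use $W\times W\subset T^*P$ as a neighborhood of its diagonal.

\begin{lemma}\label{swap}
There are $C,r_0>0$ such that, if $\phi\in\Ham(M)$, $x\in M$ and $0<2\|\phi\|\leq r\leq r_0$, then there is a path $(\Theta^t)_{t\in[0,1]}$ in $\Ham(P)$, generated by a Hamiltonian of absolute value at most $Cr^2$, with
\[
\Theta^0=\phi\times\phi^{-1},\qquad\|\Theta^t\|\leq C\|\phi\|,\qquad\Theta^1=\Id\ \text{ on }B(x,r/2)^2 .
\]
\end{lemma}

\begin{proof}
The exchange of the factors of $\C^n\times\C^n$ is unitary, so it is generated by a quadratic Hamiltonian. Cut this Hamiltonian off, rescale it, and transport it by a Darboux chart from a finite atlas, translated so as to be centered at $x$. We get a flow $\sigma_t$ on $P$ with Hamiltonian bounded by $Cr^2$, such that $\sigma_1(y,z)=(z,y)$ on $B(x,r)^2$. Rescaling preserves Lipschitz constants, so those of $\sigma_t^{\pm1}$, $t\in[0,1]$, are bounded independently of $r$ and $x$. Take
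$\Theta^t=\sigma_t^{-1}\circ(\phi\times\Id)\circ\sigma_t\circ(\Id\times\phi^{-1})$.
\end{proof}

\subsection{Bounding $\gamma$}\label{sec:spectral}
We use the sheaf quantization of Guillermou \cite{Gu} and Viterbo \cite{Vi}. Let $N$ be a closed connected manifold and $L\subset T^*N$ a closed connected exact Lagrangian with a chosen primitive. There is a unique $F\in D^b(\kk_{N\times\R})$ whose microsupport, away from the zero section, lies in the cone over the Legendrian lift of $L$, and such that $F_t=F|_{N\times\{t\}}$ is $0$ for $t\ll0$ and $\kk_N$ for $t\gg0$. It is a simple sheaf. There are compatible morphisms $F_t\to F_s$ for $s\leq t$, and hence morphisms $\kk_N\to F_t$. Write $F^x=F|_{\{x\}\times\R}$. We need the following properties.

\begin{enumerate}[i.]
\item $\gamma(L)=t_+-t_-$, where $t_-$ (resp.\ $t_+$) is the infimum of the $t$ for which $H^*(N;\kk)\to H^*(N;F_t)$ is nonzero (resp.\ injective). See \cite{Vi} and \cite[\S2.2]{GV}.
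\item If $L$ is moved by a Hamiltonian of absolute value less than $c$, then for suitable primitives the two sheaves are $c$-interleaved \cite{GKS,AI}. So are their restrictions to $\{x\}\times\R$.
\item If $L\subset\{|p|\leq\ell\}$, then $F^x$ and $F^y$ are $c$-interleaved for every $c>\ell\,\mathrm{dist}(x,y)$. This is the homotopy estimate of \cite{AI}, applied to the restriction of $F$ to a geodesic.
\item The sheaf of $L\times L'$ is the convolution, in the variable $t$, of the sheaves of $L$ and $L'$. This follows from uniqueness and the standard bounds for microsupports.
\end{enumerate}

Let $V_t(x)$ be the total cohomology of the stalk of $F$ at $(x,t)$, and let $V'_t(x)$ be the cokernel of $\kk\to V_t(x)$. Set
\begin{align*}
h(x)&=\inf\{t:\ \kk\to V_t(x)\text{ is nonzero}\},\\
\beta(x)&=\inf\{c\geq0:\ V'_{t+c}(x)\to V'_t(x)\text{ is zero for all }t\}.
\end{align*}
A $c$-interleaving changes $h$ by at most $c$ and $\beta$ by at most $2c$. If $x$ is a regular value of $L\to N$, then $F^x$ is a finite sum of shifted sheaves $\kk_{[a,b)}$, exactly one of which has $b=\infty$. In that case $h(x)$ is the endpoint of the infinite bar and $\beta(x)$ is the length of the longest finite bar.

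Biran and Cornea \cite{BC} bounded $\gamma$ in terms of the boundary depth with a fiber. We need a version with the right leading term. A related d\'evissage appears in \cite{GV}.

\begin{lemma}\label{ghost}
We have $\gamma(L)\leq\osc h+2(\dim N+1)\sup\beta$.
\end{lemma}

\begin{proof}
Put $m=\dim N+1$ and take $b>\sup\beta$. A morphism of complexes on $N$ which vanishes on the cohomology of all stalks raises the filtration of the hypercohomology spectral sequence. That sequence has $m$ columns, so a composition of $m$ such morphisms is zero on $H^*(N;\cdot)$.

If $t<\min h$, then $V_s(x)=V'_s(x)$ for all $x$ and all $s\leq t$, so $F_s\to F_{s-b}$ vanishes on stalk cohomology. Hence $H^*(N;F_t)\to H^*(N;F_{t-mb})$ is zero, and $t_-\geq\min h-mb$.

If $t>\max h$, the cone $Q_t$ of $\kk_N\to F_t$ has stalk cohomology $V'_t(x)$. Complete $F_{t+b}\to F_t$ and the identity of $\kk_N$ to a morphism of triangles. The resulting map $Q_{t+b}\to Q_t$ vanishes on stalk cohomology. The connecting map $H^*(N;Q_{t+mb})\to H^{*+1}(N;\kk)$ factors through $m$ such maps, so it is zero. Hence $t_+\leq\max h+mb$.
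\end{proof}

\begin{proof}[Proof of Proposition \ref{spectral}]
Let $\eps=\|\phi\|>0$, and let $F$ and $\bar F$ be the sheaves of $\Gamma_\phi$ and $\Gamma_{\phi^{-1}}$. By \eqref{chart} and (iii), the function $h$ of $F$ is $(\eps+C\eps^2)$-Lipschitz for $d_\omega$, so $\osc h\leq D\eps+C\eps^2$. By Lemma \ref{ghost} it remains to prove that $\beta(x)\leq C\eps^2$. Since $\beta$ is continuous by (iii), we may assume that $x$ is a regular value of the projections of both graphs.

Apply Lemma \ref{swap} with $r=K\eps$. By \eqref{chart}, if a point $(w,\Theta^1(w))$ lies over the $\eps$-ball about $(x,x)\in P$, then $d(w,(x,x))\leq C\eps$, with $C$ independent of $K$. So, for a fixed large $K$, the graph of $\Theta^1$ coincides with the zero section over that ball. Its sheaf therefore restricts at $(x,x)$ to a single infinite bar. By (ii), the finite bars at $(x,x)$ of the sheaf of $\Gamma_{\Theta^0}=\Gamma_\phi\times\Gamma_{\phi^{-1}}$ have length at most $CK^2\eps^2$. By (iv), this restriction is the convolution $F^x*\bar F^x$. Since $\bar F^x$ has an infinite bar, a translate of $F^x$ is a direct summand of it. Thus $\beta(x)\leq CK^2\eps^2$.
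\end{proof}

\subsection{An energy--capacity inequality for $\gamma$}\label{sec:capacity}
We prove Proposition \ref{capacity}. The scheme is that of the usual sharp energy--capacity inequality (see \cite{Us}), with continuation in small steps as in \cite{Oh}. Hamiltonians supported in the ball may push $\Delta$ out of $W$. We therefore work in $M\times M$, below the bubbling threshold, following Chekanov \cite{Ch} and Kislev--Shelukhin \cite{KS}.

\medskip\noindent\emph{Truncated Floer complexes.}
Let $W'\subset W$ be the open disk bundle of half the radius. We assume that $\Gamma=\Gamma_\phi\subset W'$. Fix compatible almost complex structures on $M\times M$ and on $T^*M$ which agree on $W$, the second being convex at infinity. Transversality for nonconstant solutions will be achieved by small domain-dependent perturbations supported in $W'$, a region which all our solutions enter. By the monotonicity lemma there is $\hbar>0$, independent of $\phi$, with the following two properties.
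\begin{enumerate}[(a)]
\item Nonconstant holomorphic spheres, and disks with boundary on $\Delta$ or $\Gamma$, have area greater than $2\hbar$. (By exactness they must leave $W$.)
\item In either manifold, a Floer solution of energy at most $2\hbar$, with boundary on $\Delta\cup\Gamma$ and Hamiltonian term supported in $W'$, stays in $W$.
\end{enumerate}

Let $R$ be the quotient by $T^\hbar$ of the Novikov ring $\{\sum a_iT^{e_i}:a_i\in\kk,\ 0\leq e_i\to\infty\}$, and let $\mathfrak m$ be its maximal ideal. Fix a function $\kappa(t)\geq0$ of integral $1$, supported in $[1/4,3/4]$. For a function $H$ on $M\times M$ and $L\in\{\Delta,\Gamma\}$, let $C_L(H)$ be the free $R$-module on the chords of $\kappa H$ from $\Delta$ to $L$, assumed nondegenerate.

We count each solution with the weight $T^E$, where $E$ is its topological energy, that is, the drop in action along it. We only use nonincreasing homotopies of Hamiltonians, so $E\geq\iint|\partial_su|^2$. By (a), no bubbling affects counts in $R$. The usual arguments then give a differential on $C_L(H)$, and continuation chain maps $C_L(H)\to C_L(H')$ for $H\geq H'$.

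A cycle $v$ in the Floer complex of $(\Gamma,\Delta)$ over $R$ defines a chain map
\[
\mu:C_\Gamma(H)\to C_\Delta(H),
\]
the product with $v$. It counts Floer strips for $\kappa H$ whose upper boundary passes from $\Gamma$ to $\Delta$ at the point $(0,1)$, with a corner at a generator of $v$. Sliding the continuation region past the corner shows that $\mu$ commutes with continuation maps up to chain homotopy.

\medskip\noindent\emph{The Hamiltonians.}
Let $B$ be the displaced ball, with coordinate $z$ and center $o$, and let $0<m<\min(a,\hbar)$. Choose $G=g(\pi|z|^2)\geq0$, supported in the interior of $B$, with $g(0)=m$ and $-1<g'\leq0$. Choose a Morse function $f\geq0$ on $M$ which is a decreasing affine function of $|z|^2$ on $B$, has $o$ as its only local maximum, and has no critical point fixed by $\phi$. (The last condition excludes $s$-independent solutions from the definition of $\mu$ and of its homotopies.) We scale $f$ to be as small as we like.

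Write $\hat f(x,y)=f(y)$ and $\hat G(x,y)=G(y)$. Take a cutoff function $0\leq\chi\leq1$, supported in $W'$ and equal to $1$ near $\Delta\cup\Gamma$. For a large integer $l$, put
\[
H_0=\chi\hat f,\qquad H_{j+1}=\hat f+\tfrac jl\,\hat G\quad(0\leq j\leq l).
\]
These functions increase with the index. They all have the same chords from $\Delta$ to $\Delta$, namely the critical points of $f$, and these are nondegenerate. They also have the same nondegenerate chords from $\Delta$ to $\Gamma$, and they all agree near these chords. Indeed, the flow of $f+\frac jlG$ preserves $B$, whereas $\phi$ displaces $B$. Let $\Psi_L:C_L(H_{l+1})\to C_L(H_0)$ be the composition of the $l+1$ successive continuation maps.

A continuation solution with $E=0$ is a constant solution at a chord along which the Hamiltonian does not change. For large $l$ all constant solutions are regular, because their linearized operators are close to translation invariant invertible ones. Hence $\Psi_\Gamma\equiv\Id$ modulo $\mathfrak m$, and so $\Psi_\Gamma$ is an isomorphism. Likewise, listing $o$ first,
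\begin{equation}\label{diag}
\Psi_\Delta\equiv\mathrm{diag}(0,1,\dots,1)\pmod{\mathfrak m}.
\end{equation}

We claim that $\det\Psi_\Delta\in T^mR$ for large $l$. In a step from $H_{j+1}$ to $H_j$ with $j\geq1$, consider a solution $u$ starting at $o$ with $E\leq m/l$. The data range in a compact family independent of $l$. So, by the mean value inequality, $\partial_su$ is uniformly small for large $l$. Each path $u(s,\cdot)$ is then close to a chord, and by continuity this chord is always $o$. Thus $u$ is homotopic to the constant solution, and $E=m/l$. In each of these $l$ steps the column of $o$ is therefore divisible by $T^{m/l}$, which proves the claim.

By \eqref{diag} and Gaussian elimination, the cokernel of $\Psi_\Delta$ is generated by $o$ and is isomorphic to $R/(\det\Psi_\Delta)$.

\medskip\noindent\emph{Conclusion.}
In $T^*M$, choose homogeneous cycles $u\in CF(\Delta,\Gamma;H_0)$ and $v\in CF(\Gamma,\Delta)$ whose product represents the unit, and whose action levels add up to at most $\gamma(\Gamma)+\max f$. The only generator of $CF(\Delta,\Delta;H_0)$ in the degree of the unit is $o$. So $o$ is a cycle, and the product of $u$ and $v$ equals $o$.

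By (b), the truncated operations for $H_0$ count the same solutions in $M\times M$ as in $T^*M$. Multiply each generator $x$ in $u$ by $T^{\alpha-\mathcal A(x)}$, where $\mathcal A$ is the action and $\alpha$ is the action level of $u$, and do the same for $v$. We obtain cycles over $R$ with
\[
\mu(u)=T^c\,o\ \text{ in }C_\Delta(H_0),\qquad 0\leq c\leq\gamma(\Gamma)+2\max f .
\]
Write $u=\Psi_\Gamma(u')$, where $u'$ is a cycle. Then $T^co-\Psi_\Delta(\mu(u'))$ is a boundary. The cokernel of $\Psi_\Delta$ is a quotient complex generated by the cycle $o$, so its differential is zero and all boundaries vanish in it. Hence $T^c\in(\det\Psi_\Delta)\subset T^mR$. As $m<\hbar$, this gives $c\geq m$. Letting $f\to0$ and $m\to\min(a,\hbar)$ proves Proposition \ref{capacity}. \qed

\subsection{Exactness of the graph}\label{sec:exact}
We prove Proposition \ref{exact}. The leading part of the Floer differential of a $C^0$--small map will turn out to be a simplicial differential with coefficients in a rank one local system. A nonzero period of $\theta_\phi$ forces this local system to have infinite order, and for a Hamiltonian map this is impossible. The use of flat line bundles to detect flux is due to Ono \cite{On}. The control of fixed points in Step 1 is the $\eps$-shift method of \cite{Se1,BHS}.

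Let $\Lambda$ be the Novikov field over $\C$, with valuation $\nu(T^E)=E$. The valuation of a matrix is the least valuation of its entries. We use the following facts about Hamiltonian Floer homology on an arbitrary closed symplectic manifold $P$, with any compatible $J$. See \cite{FO}, and \cite{On} for local coefficients.

\begin{enumerate}[(F1)]
\item Let $H$ be nondegenerate and let $\rho$ be a rank one complex local system. The $\Lambda$-span of the contractible $1$-periodic orbits carries a differential $\partial^\rho$, odd for the $\Z/2$-grading, whose homology has dimension $\dim H_*(P;\rho)$. Its entries are sums of terms $n_u\rho(u)T^{E(u)}$ over classes of broken Floer trajectories $u$ with sphere bubbles. Here $E(u)$ is the total energy, $\rho(u)$ is the transport along $u(\cdot,1/2)$, and $n_u\in\mathbb Q$ does not depend on $\rho$. We write $\partial$ when $\rho$ is trivial.
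\item Linear interpolation between $H$ and $H'$ gives chain maps $\Phi$ and $\Phi'$ in the two directions. Their entries are similar sums over continuation solutions, each exponent being at least the energy minus $\int\max|H_t-H'_t|\,dt$. Moreover $\Phi'\Phi=\Id+\partial S+S\partial$, where $\nu(S)\geq-\int\osc(H_t-H'_t)\,dt$.
\end{enumerate}

\medskip\noindent\emph{Step 1: the setting.}
Suppose that $\phi_k\to\Id$ and that no $\theta_{\phi_k}$ is exact. Lemma \ref{swap}, with $r=r_0$, gives $\Theta_k\in\Ham(P)$ which converge to $\Id$ and equal $\Id$ on a fixed open ball $U$. The forms $\theta_k=\theta_{\Theta_k}$ are not exact, because a Hamiltonian isotopy of Lagrangians preserves the class of $p\,dq$. We write $\theta_k(c)$ for the integral along a path $c$.

Take a smooth triangulation of $P$. We use the same letter for a simplex and its barycenter. We write $\tau\leq\sigma$ if $\tau$ is a face of $\sigma$, and $\sigma\tau$ for the segment from $\sigma$ to $\tau$. The handle decomposition associated with the triangulation gives a Morse function $f$ and a gradient-like field $\xi$ with these properties:
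\begin{itemize}
\item the critical points are the barycenters, and both $f(\sigma)$ and the index of $\sigma$ equal $\dim\sigma$;
\item if $\tau$ is a facet of $\sigma$, exactly one flow line joins them, and it is transverse;
\item each simplex $\sigma$ lies inside a compact ball $N_\sigma$, a smoothing of the union of the handles of its faces. It contains no critical points other than these faces, and $\xi$ points outward along $\partial N_\sigma$.
\end{itemize}
After moving these data by a diffeomorphism, the Morse charts are Darboux charts. There is then a compatible $J$ with $\nabla f=\xi$: take the standard one near the critical points, and elsewhere impose $J\xi=X_f$, which is possible since $\omega(\xi,X_f)=df(\xi)>0$. Let $O$ be a union of disjoint small balls about the critical points, whose closure misses every $\partial N_\sigma$.

For each critical point $\sigma$, choose $\psi_\sigma:P\to[0,1]$, supported in its component of $O$ and equal to $1$ near $\sigma$. For each facet $\tau$ of $\sigma$, put
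\[
f_{\sigma\tau}=f-\eta\psi_\sigma+\eta\psi_\tau .
\]
Let $\mathcal F$ be the union of the segments from $f$ to the functions $f_{\sigma\tau}$. We fix $\eta>0$ so small that $\xi$ is gradient-like for every member of $\mathcal F$, and that $10\eta<\min(1,c_1)$. Here $c_1$ is the constant of Lemma \ref{traj} below, which depends only on $f$, $J$ and $O$.

Passing to a subsequence, there is a simple edge cycle $c$ with $\theta_k(c)>0$ for all $k$. Let $v_0,\dots,v_l=v_0$ be its vertices and $e_i=[v_{i-1},v_i]$ its edges. Let $I_i$ be an arc in the closure of the descending manifold of $e_i$ which starts at $v_{i-1}$, passes through $e_i$, and stops just short of $v_i$, at a point where $f_{e_iv_{i-1}}<\eta$. These arcs are disjoint. Finitely many disjoint arcs and points can be moved into $U$ by a Hamiltonian diffeomorphism, after contracting each arc along itself. Conjugation by a fixed Hamiltonian diffeomorphism preserves $[\theta_k]$ for large $k$. So we may assume that $U$ contains the arcs $I_i$ and all the critical points. Since $\theta_k=0$ on $U$, we get
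\begin{equation}\label{period}
\textstyle\sum_i\theta_k(e_iv_i)=\theta_k(c)>0 .
\end{equation}

Put $\eps_k=\|\Theta_k\|$ and $\lambda=\lambda_k=\sqrt{\eps_k}$. We claim that $\theta_k(\sigma\tau)=O(\eps_k)=o(\lambda)$. A closed exact Lagrangian in $T^*P$ has a graph selector, that is, a Lipschitz function whose differential lies in it almost everywhere \cite{AOO}. Applied to the fiberwise translate $\Gamma_{\Theta_k}-\theta_k$, this gives a function $h$ with $|\theta_k+dh|\leq C\eps_k$ almost everywhere. Pairing with closed forms shows that $[\theta_k]=O(\eps_k)$. The claim follows by closing up the segment $\sigma\tau$ inside $U$.

Fix a Hamiltonian isotopy from $\Id$ to $\Theta_k$, and reparametrize it so that its Hamiltonian $K_t$ is supported in $0<t<\delta$. Here $\delta$ will be very small, depending on $k$. Constants $C_k$ may depend on $k$ but not on $\delta$. To a function $F$ on $P$ we associate the Hamiltonian
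\[
K_t+\lambda\kappa(t)F,\qquad t\in\R/\Z,
\]
where $\kappa\geq0$ has integral $1$ and is supported in $[1/4,3/4]$. Its time-one map is $\phi^1_{\lambda F}\Theta_k$.

Suppose that $F$ is Morse, with all its critical points in $U$. For large $k$, these are the only fixed points, and they are nondegenerate. Indeed, $\lambda F$ is $C^2$--small, and outside $U$ its flow moves points by at least $\lambda/C>\eps_k$. This holds uniformly for $C^2$--bounded families of such functions which agree outside a compact subset of $U$. The corresponding orbits are freely homotopic to each other, since $U$ is connected. By (F1) one of them is contractible, so all are.

\medskip\noindent\emph{Step 2: lower bounds for energies.}

\begin{lemma}\label{traj}
There is $c_1>0$ such that the following holds for large $k$ and small $\delta$.
\begin{enumerate}[\rm(a)]
\item A continuation solution for a homotopy in $\mathcal F$ which joins distinct critical points has energy at least $c_1\lambda$.
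\item Let $u$ be a Floer trajectory for $F\in\mathcal F$, from $\sigma$ to $\tau$, with energy $E\leq2\lambda$. Then $\tau\leq\sigma$, and $u(\cdot,1/2)$ is homotopic to $\sigma\tau$ with fixed ends.
\item In that case $E\geq\lambda(F(\sigma)-F(\tau))+\theta_k(\sigma\tau)-C_k/|\log\delta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation is $\partial_su+J(\partial_tu-X_H)=0$. Put $e(s)=\|\partial_su(s,\cdot)\|_{L^2}$, so that the energy is $\int e^2$. Comparing $u(s,\cdot)$ with the flow of $K$ gives
\begin{equation}\label{seam}
d\big(u(s,t),\Theta_k(u(s,-t'))\big)\leq C_k\int_{-t'}^{t}|\partial_su(s,\cdot)|
\qquad(\delta\leq t\leq\tfrac14,\ \ 0\leq t'\leq\tfrac14).
\end{equation}
Take $\delta$ with $C_k\sqrt\delta\leq\lambda$. The path $u_s=u(s,\cdot)|_{[\delta,1]}$ has length at most $e+C\lambda$. By \eqref{seam}, its endpoints are at distance at most $C(\lambda^2+\lambda e)$.

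Suppose that $e\leq\lambda$ and that $u_s$ has a point $y\notin O$. In a chart, the difference of its endpoints is then $\lambda X_f(y)+O(e+\lambda^2)$, and $|X_f(y)|$ is bounded below. Hence there is $c_0>0$ such that, for large $k$,
\begin{equation}\label{inO}
e(s)\leq c_0\lambda\quad\Longrightarrow\quad u_s\subset O .
\end{equation}

(a) Let $\chi$ be $1$ on the component of $O$ containing the initial point, and $0$ on the other components. Put $\bar\chi(s)=\int_\delta^1\chi(u(s,t))\,dt$. Then $|\bar\chi'|\leq Ce$, and $\bar\chi'=0$ when $e\leq c_0\lambda$, by \eqref{inO}. So $|\bar\chi'|\leq Ce^2/\lambda$ for all $s$. Integrating gives (a).

(b) Lift $u|_{\R\times[\delta,1]}$ to the universal cover of $P$, and let $\tilde N_\sigma$ be the lift of $N_\sigma$ containing its initial point. Now let $\chi$ be supported in $\tilde N_\sigma$, equal to $1$ there except in a thin collar of the boundary lying outside the lift of $O$, and such that $d\chi(\xi)\leq0$. On the support of $d\chi$ we have $\partial_su=-J\partial_tu-\lambda\kappa\xi$. Hence
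\[
\bar\chi'(s)\geq-\int_{u_s}d\chi\circ J\geq-C(e^2+\lambda^2).
\]
For the second inequality, note that the integral of a fixed $1$-form along a path is bounded by a constant times the squared length plus the distance in $P$ between the endpoints. For short paths this is seen in a chart, and for long ones it is obvious. By \eqref{inO} we get $\bar\chi'\geq-Ce^2$ for all $s$. Thus $\bar\chi(+\infty)\geq1-\delta-2C\lambda>0$. The lift therefore ends in $\tilde N_\sigma$, which proves (b).

(c) For $\sqrt\delta\leq t\leq1/2$, put $w(s,t)=(u(s,-t),u(s,t))\in P\times P$. We first check that $w$ takes values in the Weinstein neighborhood. The mean value inequality, on disks of radius $t/2$, gives $|\partial_su(s,\pm t)|\leq C\sqrt\lambda/t$. Choose $s'\in[s,s+t]$ with $e(s')^2\leq E/t$, and join $(s,-t)$ to $(s,t)$ by three segments, through $(s',-t)$ and $(s',t)$. Apart from $\{s'\}\times[0,\delta]$, their images have total length at most $C\sqrt\lambda$. By \eqref{seam}, the images of the ends of the omitted piece are within $\eps_k+C_k\delta^{1/4}$ of each other. This proves the assertion.

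Since $w(\cdot,1/2)$ lies in the diagonal, Stokes' theorem computes the energy of $u$ on $\R\times[t,1-t]$. For $\sqrt\delta\leq t\leq1/4$ we obtain
\begin{equation}\label{stokes}
E\geq\lambda(F(\sigma)-F(\tau))+\int_{w(\cdot,t)}p\,dq .
\end{equation}
The inclusion of $\Gamma_{\Theta_k}$ in the Weinstein neighborhood is a homotopy equivalence. So we can write $p\,dq=\alpha+\alpha'$ there, where $\alpha$ is closed and the covector $\alpha'$ is zero at every point of $\Gamma_{\Theta_k}$. By (b) and homotopy invariance, $\int_{w(\cdot,t)}\alpha=\theta_k(\sigma\tau)$.

Put $b(s,t)=|\partial_su(s,t)|+|\partial_su(s,-t)|$. By \eqref{seam}, $|\alpha'|\leq C_k\int_0^tb(s,\cdot)$ at the point $w(s,t)$. The inequalities of Cauchy--Schwarz and Hardy give
\[
\int_{\sqrt\delta}^{1/4}\Big|\int_{w(\cdot,t)}\alpha'\Big|\,\frac{dt}t
\leq C_k\int_\R\int_0^{1/4}b(s,t)\Big(\frac1t\int_0^tb(s,\cdot)\Big)\,dt\,ds\leq C_kE .
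\]
So for some $t$ the integral of $\alpha'$ is at most $C_k/|\log\delta|$ in absolute value. Use this $t$ in \eqref{stokes}.
\end{proof}

Parts (b) and (c) extend to broken trajectories with bubbles. Indeed, at most $\dim P$ components join distinct critical points, and the others have nonnegative energy and trace null-homotopic paths. We fix $\delta$ so small that the total error $\zeta$ in (c) satisfies $\zeta\leq\eps_k$ and $l\zeta<\theta_k(c)$.

Let $\partial_{\tau\sigma}$ be the coefficient of $\tau$ in $\partial\sigma$, for a function $F\in\mathcal F$. Diagonal entries vanish by parity. Modulo terms of valuation greater than $2\lambda$, the entry $\partial^\rho_{\tau\sigma}$ is therefore zero unless $\tau<\sigma$, in which case it equals $\rho(\sigma\tau)\partial_{\tau\sigma}$. Moreover, for $\tau<\sigma$,
\begin{equation}\label{below}
\nu(\partial_{\tau\sigma})\geq\min\big\{2\lambda,\ \lambda(F(\sigma)-F(\tau))+\theta_k(\sigma\tau)-\zeta\big\}.
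\end{equation}

\medskip\noindent\emph{Step 3: upper bounds for valuations.}
From now on, $\partial$ is the differential associated with $f$.

\begin{lemma}\label{above}
If $\tau$ is a facet of $\sigma$, then $\nu(\partial_{\tau\sigma})/\lambda\to1$ as $k\to\infty$. If $(\sigma,\tau)=(e_i,v_{i-1})$, then $\nu(\partial_{\tau\sigma})\leq\lambda$ for large $k$.
\end{lemma}

\begin{proof}
Let $f'=f_{\sigma\tau}$, with differential $\partial'$, and let $0<b<\eta/2$. Suppose that $F$ is a Morse function whose critical points are those of $f$ other than $\sigma$ and $\tau$, and that
\begin{equation}\label{cancel}
\osc(F-f')\leq1-2\eta+b .
\end{equation}
We show that $\nu(\partial_{\tau\sigma})\leq(1+b)\lambda$ for large $k$. The threshold for $k$ depends on $F$ only through the description of the fixed points in Step 1.

The composition of the continuation maps from $f'$ to $F$ and back is not invertible, for reasons of dimension. By (F2) this forces $\nu(\partial')\leq(1-2\eta+b)\lambda$. By \eqref{below}, all entries of $\partial'$ other than $\partial'_{\tau\sigma}$ have valuation at least $(1-\eta-o(1))\lambda$. Hence
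\[
\nu(\partial'_{\tau\sigma})\leq(1-2\eta+b)\lambda .
\]

Now let $\Phi$ and $\Phi'$ be the continuation maps from $f$ to $f'$ and back. Their entries have valuation at least $-\eta\lambda$. By Lemma \ref{traj}(a), the off-diagonal ones have valuation at least $(c_1-\eta)\lambda$. By (F2) and \eqref{below}, $\nu(\Phi'\Phi-\Id)>0$. So each product $\Phi'_{xx}\Phi_{xx}$ has valuation zero, and $|\nu(\Phi_{xx})|\leq\eta\lambda$. The $(\tau,\sigma)$ entry of $\partial'\Phi=\Phi\partial$ gives
\[
\nu(\partial'_{\tau\sigma}\Phi_{\sigma\sigma}-\Phi_{\tau\tau}\partial_{\tau\sigma})\geq(1+c_1-3\eta-o(1))\lambda>\lambda .
\]
The first product has valuation at most $(1-\eta+b)\lambda<\lambda$, so the second has the same valuation. Hence $\nu(\partial_{\tau\sigma})\leq(1+b)\lambda$.

It remains to construct $F$. The interval $[f'(\tau),f'(\sigma)]$ has length $1-2\eta$, and its preimage contains no other critical point. Compose $f'$ with an increasing diffeomorphism $\varphi$ of $\R$ which makes this interval very short and satisfies $0\leq t-\varphi(t)\leq1-2\eta$. Then cancel $\sigma$ and $\tau$ between two nearby regular levels, by \cite[Theorem 5.4]{Mi}. This gives \eqref{cancel} for any fixed $b$. Together with \eqref{below}, it proves the first assertion.

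For the second assertion we must let $b\to0$ with $k$ fixed. Extend $I_i$ slightly beyond $v_{i-1}$, and choose coordinates $(x,y)$ on a thin tube about it, inside $U$, in which $f'=a(x)+|y|^2$. Near the two critical points these are Morse coordinates, and elsewhere the equation defines $x$. The function $a$ decreases to $\eta$, increases to $1-\eta$, and then decreases below $\eta$.

Choose smooth functions $a_0,a_1\leq a$, equal to $a$ near the ends, with $a_0'\leq0$, $a_1'<0$ and $a-a_0\leq1-2\eta$. (The function $a_0$ equals $\eta$ between the two critical points.) Put $a_r=(1-r)a_0+ra_1$ and
\[
F_r=f'-(a-a_r)(x)\,\chi(|y|^2),
\]
where $\chi$ is a nonincreasing cutoff function with $\chi(0)=1$. For $0<r\leq1$ the function $F_r$ has no critical point in the tube, since $\partial F_r/\partial|y|^2\geq1$ and $a_r'<0$. The family is $C^2$--bounded and agrees with $f'$ outside a compact subset of $U$. So one threshold for $k$ serves for all $r$. As $r\to0$, \eqref{cancel} holds with $b\to0$.
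\end{proof}

By \eqref{period}, \eqref{below} and Lemma \ref{above}, for large $k$ we have
\begin{equation}\label{holonomy}
\nu(g_k)\geq\theta_k(c)-l\zeta>0,\qquad\text{where}\quad g_k=\prod_{i=1}^l\frac{\partial_{v_ie_i}}{\partial_{v_{i-1}e_i}} .
\end{equation}

\medskip\noindent\emph{Step 4: the limiting local system.}
Fix a nonprincipal ultrafilter on the integers $k$. On the corresponding ultrapower of $\Lambda$, consider the function $(x_k)\mapsto\lim\nu(x_k)/\lambda_k\in[-\infty,\infty]$. The elements where it is nonnegative form a valuation ring, whose maximal ideal consists of those where it is positive. Let $\K\supset\C$ be the residue field.

By Steps 2 and 3, the matrices $T^{-\lambda}\partial$ reduce to a differential over $\K$ whose $(\tau,\sigma)$ entry is nonzero exactly when $\tau$ is a facet of $\sigma$. Write this entry as the incidence number times $w_{\tau\sigma}\in\K^*$. The relation $\partial^2=0$ says that the products of the $w$'s along the two routes from a simplex to a face of codimension two agree. So the $w$'s define a rank one local system $\mathcal L$ over $\K$, and our complex is the simplicial chain complex with coefficients in $\mathcal L$.

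The holonomy of $\mathcal L$ along $c$ is, up to sign, the residue of $(g_k)$. By \eqref{holonomy}, $\nu(g_k^j-1)=0$ for every $j\geq1$. Thus $\mathcal L$ has infinite order.

On the other hand, $T^{-\lambda}\partial^\rho$ reduces to the simplicial differential with coefficients in $\mathcal L\otimes\rho$. Rank cannot increase under reduction, so (F1) gives
\begin{equation}\label{jump}
\dim_\K H_*(P;\mathcal L\otimes\rho)\geq\dim_\C H_*(P;\rho)\qquad\text{for all }\rho .
\end{equation}
In the algebraic group $\mathrm{Hom}(H_1(P;\Z),\C^*)$, consider the Zariski closed sets
\[
V=\{\rho:\dim H_*(P;\rho)\geq\dim H_*(P;\C)\},\qquad Z=\bigcap_{\rho\in V}\rho^{-1}V\subset V .
\]
The trivial character is isolated in $V$, because each twisted Betti number is upper semicontinuous and $H_0(P;\rho)=0$ for $\rho\neq1$. The set $Z$ is a closed submonoid of an algebraic group, and hence a subgroup. The identity is isolated in it, so it is finite. By \eqref{jump}, $\mathcal L$ is a $\K$-point of $Z$. Therefore $\mathcal L$ has finite order. This contradiction proves Proposition \ref{exact}. \qed

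\subsection{Displacing a ball along a diameter}
We finish with the proof of Proposition \ref{lower}. Take a unit speed minimizing $d_\omega$-geodesic of length $D$, from $x_0$ to $x_1$, and extend it slightly. In Fermi coordinates $(t,y)$ about it, the metric is Euclidean up to $O(|y|^2)$.

We complete $t$ to Darboux coordinates $(s,t,z)\in\R^2\times\C^{n-1}$ near the geodesic, in which $X_t=\partial_s$ and the geodesic is $\{s=0,\ z=0\}$. To do so, choose a hypersurface having the geodesic as a characteristic. It is transverse to $X_t$. Let $s$ be the flow time from it, and let $z$ be Darboux coordinates on its local space of characteristics. Consider the open set
\[
Y=\{0<s<2\eps,\quad 0<t<D,\quad\pi|z|^2<2\eps\min(t,D-t)\}.
\]
On $Y$ we have $|y|^2\leq C\eps(\eps+\min(t,D-t))$.

We claim that $t|_Y$ is $(1+C\eps)$-Lipschitz for the distance $d_\omega$ of $M$. For $x\in Y$, a straight segment in Fermi coordinates gives
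\[
d_\omega(x_0,x)\leq(1+C|y|^2)\sqrt{t^2+|y|^2}\leq t(x)+C\eps .
\]
Similarly $d_\omega(x,x_1)\leq D-t(x)+C\eps$. Since $d_\omega(x_0,x_1)=D$, the triangle inequality gives
\[
|t(x)-t(x')|\leq d_\omega(x,x')+C\eps\qquad(x,x'\in Y).
\]
This proves the claim for pairs at distance at least a small fixed $r_1$. For closer pairs, the minimizing geodesic between them stays in $\{|y|\leq C\sqrt\eps\}$, by smooth dependence on its endpoints. In that region $|dt|\leq1+C\eps$, and the claim follows.

Extend $t|_Y$ to $M$ with the same Lipschitz constant. Given a compact set $Y_0\subset Y$, smooth this extension without changing it near $Y_0$, at an arbitrarily small cost in the Lipschitz constant. We get a smooth function $H$ with $H=t$ near $Y_0$ and $|X_H|=|dH|\leq1+C\eps$, where $C$ does not depend on $Y_0$. Put $\eps'=\eps/(1+C\eps)$ and $\phi=\phi_H^{\eps'}$. Then $\|\phi\|\leq\eps$.

Let $a<D\eps'$. There is an area preserving embedding $w\mapsto(s,t)$ of the disk $\{\pi|w|^2\leq a\}$ into $(0,\eps')\times(0,D)$ such that
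\[
2\eps'|t-D/2|<\pi|w|^2+D\eps'-a .
\]
It is obtained by sending concentric circles to nested rounded rectangles; see \cite[\S3.1]{Sc}. Take its product with the identity in $z$. On the ball $\{\pi|w|^2+\pi|z|^2\leq a\}$ we have
\[
\pi|z|^2<D\eps'-2\eps'|t-D/2|=2\eps'\min(t,D-t),
\]
so the image $B$ of the ball lies in $Y\cap\{s<\eps'\}$. Let $Y_0$ be the union of the translates of $B$ by $[0,\eps']$ in the variable $s$. Then $\phi$ translates $B$ by $\eps'$ in this variable, and so displaces it. \qed

\begin{thebibliography}{99}

\bibitem{Ab} M.~Abouzaid. Nearby Lagrangians with vanishing Maslov class are homotopy equivalent. {\em Invent. Math.}, 189, 2012.

\bibitem{AOO} L.~Amorim, Y.-G.~Oh, and J.~Oliveira dos Santos. Exact Lagrangian submanifolds, Lagrangian spectral invariants and Aubry--Mather theory. {\em Math. Proc. Cambridge Philos. Soc.}, 165, 2018.

\bibitem{AI} T.~Asano and Y.~Ike. Persistence-like distance on Tamarkin's category and symplectic displacement energy. {\em J. Symplectic Geom.}, 18, 2020.

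\bibitem{ACLS} M.~S.~Atallah, J.-P.~Chass\'e, R.~Leclercq, and E.~Shelukhin. Weinstein exactness of nearby Lagrangians and related questions. arXiv:2410.04158.

\bibitem{BC} P.~Biran and O.~Cornea. Bounds on the Lagrangian spectral metric in cotangent bundles. {\em Comment. Math. Helv.}, 96, 2021.

\bibitem{Bu} L.~Buhovsky. Towards the $C^0$ flux conjecture. arXiv:1309.1325.

\bibitem{BHS} L.~Buhovsky, V.~Humili\`ere, and S.~Seyfaddini. The action spectrum and $C^0$ symplectic topology. {\em Math. Ann.}, 380, 2021.

\bibitem{Ch} Yu.~V.~Chekanov. Lagrangian intersections, symplectic energy, and areas of holomorphic curves. {\em Duke Math. J.}, 95, 1998.

\bibitem{FO} K.~Fukaya and K.~Ono. Arnold conjecture and Gromov--Witten invariant. {\em Topology}, 38, 1999.

\bibitem{FSS} K.~Fukaya, P.~Seidel, and I.~Smith. Exact Lagrangian submanifolds in simply-connected cotangent bundles. {\em Invent. Math.}, 172, 2008.

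\bibitem{Gu} S.~Guillermou. Sheaves and symplectic geometry of cotangent bundles. {\em Ast\'erisque}, 440, 2023.

\bibitem{GKS} S.~Guillermou, M.~Kashiwara, and P.~Schapira. Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems. {\em Duke Math. J.}, 161, 2012.

\bibitem{GV} S.~Guillermou and N.~Vichery. Viterbo's spectral bound conjecture for homogeneous spaces. arXiv:2203.13700.

\bibitem{Ka} Y.~Kawamoto. On $C^0$-continuity of the spectral norm for symplectically non-aspherical manifolds. arXiv:1905.07809.

\bibitem{KS} A.~Kislev and E.~Shelukhin. Bounds on spectral norms and barcodes. {\em Geom. Topol.}, 25, 2021.

\bibitem{Kr} T.~Kragh. Parametrized ring-spectra and the nearby Lagrangian conjecture. {\em Geom. Topol.}, 17, 2013. With an appendix by M.~Abouzaid.

\bibitem{LMP} F.~Lalonde, D.~McDuff, and L.~Polterovich. On the flux conjectures. arXiv:dg-ga/9706015.

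\bibitem{Mi} J.~Milnor. {\em Lectures on the $h$-cobordism theorem}. Princeton University Press, 1965.

\bibitem{Oh} Y.-G.~Oh. Chain level Floer theory and Hofer's geometry of the Hamiltonian diffeomorphism group. {\em Asian J. Math.}, 6, 2002.

\bibitem{On} K.~Ono. Floer--Novikov cohomology and the flux conjecture. {\em Geom. Funct. Anal.}, 16, 2006.

\bibitem{Sc} F.~Schlenk. {\em Embedding problems in symplectic geometry}. De Gruyter, 2005.

\bibitem{Se1} S.~Seyfaddini. $C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants. {\em Int. Math. Res. Not.}, 2013.

\bibitem{Se2} S.~Seyfaddini. The displaced disks problem via symplectic topology. arXiv:1307.5704.

\bibitem{Sh} E.~Shelukhin. Viterbo conjecture for Zoll symmetric spaces. {\em Invent. Math.}, 230, 2022.

\bibitem{Us} M.~Usher. The sharp energy-capacity inequality. {\em Commun. Contemp. Math.}, 12, 2010.

\bibitem{Vi} C.~Viterbo. Sheaf quantization of Lagrangians and Floer cohomology. arXiv:1901.09440.

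\end{thebibliography}

\end{document}
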